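\documentclass[11pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}

\begin{document}

\title{Symplectic structures on spin 6--manifolds with second Betti number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which closed simply--connected 6--manifolds with $b_2=1$ are
symplectic. Let $M$ be such a manifold, spin and with torsion--free homology,
and let $x$ generate $H^2(M)$. We prove that $M$ carries a symplectic form
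with $c_1=0$ whenever
$10^5+200\,(x^3)^{1/3}\le -p_1(M)x\le 8x^3-10^5$. No condition on $b_3$ is
needed. This solves the symplectic existence problem for almost all of these
manifolds with $-8<p_1x/x^3<0$, and hence, for each value of $b_3$, for a set
of diffeomorphism types of positive density.

\begin{description}
\item[2020 Mathematics subject classification:] 57R17 (53D20, 14J28)
\item[Key Words and phrases:] existence of symplectic forms, 6--manifolds,
K3 surfaces, characteristic classes
\end{description}
\end{abstract}

\section{Introduction}

Manifolds are smooth and oriented, homology and cohomology have integer
coefficients, and a class of top degree on a closed manifold is identified
with its integral.

The symplectic existence problem asks whether a closed almost complex
$2n$--manifold with a class $a$ of degree two satisfying $a^n>0$ admits a
symplectic form \cite[Chapter 14]{McS}. Taubes \cite{Ta} showed that the
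answer is negative for $n=2$. For $n\ge3$ the problem is open; see \cite{Gh}
for a recent account.

In dimension six one can prescribe some of the invariants of a symplectic
manifold. Gompf \cite{Go} realized all finitely presented fundamental groups,
and Halic \cite{Ha} realized all possible Chern numbers. Smith, Thomas and
Yau \cite{STY} proposed a search for non--K\"ahler examples with $c_1=0$.
Simply--connected ones, including examples with $b_3=0$, were found by Fine
and Panov \cite{FP1,FP2}. Further constructions with $c_1=0$ are due to
Akhmedov \cite{Ak} and to Baldridge and Kirk \cite{BK}. These results do not
prescribe the diffeomorphism type. The case $b_2=1$ is particularly
restrictive, since it excludes products and blowups and leaves only one ray
of candidates for the symplectic class. K\"ahler geometry is of limited help
here. For given Betti numbers there are only finitely many diffeomorphism
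types of spin projective 3--folds of general type, by Schreieder and Tasin
\cite{ScT}. There are finitely many families of Fano 3--folds, and only
finitely many families of Calabi--Yau 3--folds are known.

Let $M$ be a closed simply--connected spin 6--manifold with torsion--free
homology, $b_2=1$ and nonzero cubic form. Choose the generator $x\in H^2(M)$
with $x^3>0$, and put
\[
d=x^3,\qquad p=p_1(M)\,x,\qquad g=\tfrac12 b_3(M).
\]
By Wall's theorem \cite{W}, these three integers determine $M$ up to an
orientation preserving diffeomorphism, and a triple with $d>0$, $g\ge0$
occurs if and only if
\begin{equation}\label{wall}
4d\equiv p \pmod{24}.
\end{equation}
We write $M=M(d,p,g)$. All these manifolds are almost complex
\cite[Theorem 9]{W}, so no known obstruction prevents any of them from being
symplectic. Our main result is the following.

\begin{theorem}\label{mt}
Suppose that
\begin{equation}\label{range}
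10^5+200\,d^{1/3}\ \le\ -p\ \le\ 8d-10^5 .
\end{equation}
Then for every $g\ge0$ the manifold $M(d,p,g)$ admits a symplectic form
$\Omega$ with $[\Omega]=x$ and $c_1=0$.
\end{theorem}

\begin{remark}
An almost complex structure on $M$ is determined up to homotopy by $c_1$
\cite[Theorem 9]{W}. So in the range (\ref{range}) every pair consisting of a
real class of positive cube and a homotopy class of almost complex structures
with $c_1=0$ comes from a symplectic form.

The theorem does not solve the existence problem for all manifolds with
$b_2=1$. It says nothing about non--spin manifolds or about manifolds with
torsion. Our construction always gives $p<0$, so it does not apply to
$\CP^3=M(1,4,0)$. The constants in (\ref{range}) have not been optimized.
\end{remark}

\begin{corollary}\label{mc}
Fix $g\ge0$. Among the manifolds $M(d,p,g)$ with $d\le R$ and $|p|\le R$, the
proportion covered by Theorem \ref{mt} tends to $15/32$ as $R\to\infty$. For
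$g=0$, none of the manifolds covered is homotopy equivalent to a compact
K\"ahler manifold.
\end{corollary}

We join two copies of the complement of a quartic surface in $\CP^3$ by a
Hamiltonian circle cobordism whose reduced spaces are K3 surfaces. This is a
symplectic counterpart of the smoothings of Kawamata and Namikawa \cite{KN}.
Building circle actions from paths of symplectic forms on a 4--manifold, with
fixed surfaces at the corners of the path, is due to McDuff \cite{Mc}. K3
surfaces were used as reduced spaces by Kotschick \cite{Ko} and Tolman
\cite{To}, and matching pieces by hyperk\"ahler rotation is familiar from
Kovalev's work \cite{Kov}. We recognize the resulting manifold from its Wall
invariants, as Jiang \cite{J} did for conifold transitions of
$\CP^1$--bundles. The main point is that $d$ and $p$ can be read from the
Duistermaat--Heckman function, and that this function can be prescribed
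while the fixed surfaces are chosen to give the required homology.

The construction is given in Section 2. Its invariants are computed in
Section 3.1 and prescribed in Section 3.2. Theorem \ref{mt} and Corollary
\ref{mc} are proved in Section 3.3.

\section{Symplectic 6--manifolds from paths in the K3 lattice}

Let $U$ be the hyperbolic plane, let $\Lambda=U^3\oplus E_8(-1)^2$ be the K3
lattice, and put $\Lambda_\R=\Lambda\otimes\R$. Let
$0=t_0<t_1<\dots<t_{21}=T$ be integers. Consider a continuous path
$w:\R\to\Lambda_\R$ with constant derivative $e_j\in\Lambda$ on
$(t_j,t_{j+1})$ for $-1\le j\le 21$, where $t_{-1}=-\infty$ and
$t_{22}=\infty$. Put
\[
h_-=w(0),\qquad h_+=w(T),\qquad \Gamma_j=e_{j-1}-e_j\quad(0\le j\le21).
\]

\begin{definition}\label{def}
The path $w$ is \textsl{admissible} if
\begin{enumerate}
\item[(a)] $h_\pm$ are primitive vectors of $\Lambda$ of square $4$, and
$e_{-1}=4h_-$, $e_{21}=-4h_+$;
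\item[(b)] $w(t)^2>0$ for $0\le t\le T$;
\item[(c)] each $\Gamma_j$ is primitive, $\Gamma_j^2=2g_j-2$ with $g_j\ge0$,
and $w(t_j)\cdot\Gamma_j>0$;
\item[(d)] $h_-,\Gamma_0,\dots,\Gamma_{20}$ is a basis of $\Lambda$.
\end{enumerate}
\end{definition}

We first realize such a path by symplectic forms. The Fubini--Study form
$\omega_{FS}$ is normalized so that a line has area one. On a K3 surface we
identify $H_2$ with $H^2$.

\begin{lemma}\label{forms}
Let $w$ be admissible and $0<\eta<1/4$. There are a smooth K3 manifold $S$
with $H^2(S)=\Lambda$ and a continuous family of symplectic forms $\omega_t$,
$-\eta\le t\le T+\eta$, smooth between the points $t_j$, such that
$[\omega_t]=w(t)$ and
\begin{enumerate}
\item[(i)] for $t=-\eta$ and $t=T+\eta$, the manifold $(S,\omega_t)$ is
symplectomorphic to a smooth quartic with the form $(1-4\eta)\omega_{FS}$;
\item[(ii)] $\omega_{t_j}$ tames a complex structure $I_j$ for which
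$\Gamma_j$ is the class of a smooth connected complex curve $C_j$ of genus
$g_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Torelli theorem and the surjectivity of the period map in the
following form \cite[Chapter VIII, Sections 12 and 14]{BHPV}. Marked K3
surfaces with a K\"ahler class form a smooth family over the manifold of
pairs $(\kappa,[\sigma])\in\Lambda_\R\times\mathbb P(\Lambda\otimes\mathbb C)$
such that
\[
\kappa^2>0,\qquad \sigma^2=\kappa\cdot\sigma=0,\qquad \sigma\cdot\bar\sigma>0,
\]
and no vector of $\Lambda$ of square $-2$ is orthogonal to both $\kappa$ and
$\sigma$. Every marked K3 surface with a K\"ahler class occurs in this family.

Fix one of the two continuous orientations of the positive 3--planes in
$\Lambda_\R$. Let $\mathcal M$ be the set of the above pairs for which
$(\kappa,\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma)$ is positively oriented. The
projection $\mathcal M\to\{\kappa^2>0\}$ is a submersion. Its fibre over
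$\kappa$ is one component of the period domain of $\kappa^\perp$ minus a
locally finite union of complex hypersurfaces, so it is nonempty and
connected. Hence smooth paths can be lifted to $\mathcal M$ with prescribed
end points. Indeed, they lift locally, and two local lifts can be joined along
an arc in a fibre, near which the projection is a product.

Lift $w$ in this way on each linear piece, with values at the corners and at
the ends to be specified below. Trivialize the resulting family of K3
surfaces, and let $\omega_t$ be the Ricci--flat K\"ahler form in the class
$w(t)$ \cite{Y2}.

At the two ends we take marked quartics with hyperplane class $h_\pm$. Such
markings exist because $O(\Lambda)$ is transitive on primitive vectors of
square $4$. The orientation can be corrected by composing with $-1$ on a copy
of $U$ orthogonal to $h_\pm$. Cohomologous K\"ahler forms on a compact complex
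manifold are isotopic by Moser's theorem, which gives (i).

At $t_j$ choose $\kappa',\kappa''\in\Lambda_\R$ such that
$\Pi=\langle w(t_j),\kappa',\kappa''\rangle$ is a positive 3--plane. For a
general choice, the map $y\mapsto(y\cdot\kappa',y\cdot\kappa'')$ sends every
pair of linearly independent vectors of $\Lambda$ to a basis of $\R^2$. In
particular $\Pi^\perp\cap\Lambda=0$, so there is a point of $\mathcal M$ with
$\kappa=w(t_j)$ and with 3--plane $\Pi$. We take this point. Its Ricci--flat
metric is hyperk\"ahler. Let $I_j$ be the compatible complex structure whose
K\"ahler class is a positive multiple of the projection of $\Gamma_j$ to
$\Pi$. Since $w(t_j)\cdot\Gamma_j>0$, the $(1,1)$--part of $\omega_{t_j}$ with
respect to $I_j$ is a positive multiple of the K\"ahler form of $I_j$. Thus
$\omega_{t_j}$ tames $I_j$.

A vector of $\Lambda$ has type $(1,1)$ for $I_j$ exactly when its projection
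to $\Pi$ is parallel to that of $\Gamma_j$. So
$\mathrm{Pic}(S,I_j)=\Z\Gamma_j$. By Riemann--Roch,
$h^0(\Gamma_j)\ge g_j+1$, and every member of $|\Gamma_j|$ is reduced and
irreducible. For $g_j=0$ it is a smooth rational curve. For $g_j\ge1$ the
system has no base points: if $g_j=1$ two distinct members are disjoint, and
if $g_j\ge2$ this is Saint-Donat's theorem \cite{SD} on irreducible curves of
positive square. Bertini's theorem now gives $C_j$.
\end{proof}

Let $W$ be the complement in $(\CP^3,\omega_{FS})$ of a standard symplectic
tubular neighborhood $\{\pi|z|^2<\eta\}$ of a smooth quartic. Here $z$ is the
normal coordinate and $\eta$ is small.

\begin{lemma}\label{constr}
For every admissible path $w$ there is a closed symplectic 6--manifold
\[
(X_w,\Omega)=W_-\cup Z\cup W_+ ,
\]
where $W_\pm$ are copies of $W$ and $Z$ carries a semifree Hamiltonian circle
action with moment map $\mu:Z\to[-\eta,T+\eta]$. The orbit space of $Z$ is
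$S\times[-\eta,T+\eta]$, and the reduced form at a regular level $t$ has class
$w(t)$. The fixed set consists of symplectic surfaces $C_j\times\{t_j\}$ of
class $\Gamma_j$ and genus $g_j$. Their normal bundles have weights $(1,-1)$
and degree $2g_j-2$.
\end{lemma}

\begin{proof}
We build $Z$ from pieces. By the equivariant coisotropic neighborhood theorem,
two pieces can be glued along a level on which the action is free, provided
that there is a symplectomorphism of the reduced spaces which matches the
Chern classes of the two circle bundles \cite{Mc}. We normalize a connection
form $\alpha$ to have integral one on the fibres, so that $d\alpha$ represents
$-c_1$.

\textsl{Regular pieces.} Over an interval on which $w'=e_j$, let $Y\to S$ be
the circle bundle with $c_1=-e_j$. Choose a smooth family of connection forms
with $d\alpha_t=\dot\omega_t$. The form $\omega_t+dt\wedge\alpha_t$ on the
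product of $Y$ and the interval is closed and nondegenerate. Its moment map is
$t$ and its reduced forms are the $\omega_t$.

\textsl{The piece at $t_j$.} Let $s$ be the section of the $I_j$--holomorphic
line bundle $\mathcal O(C_j)$ which defines $C_j$. Give this bundle a
Hermitian metric and the Chern connection. Write it as a product
$E_1\otimes E_2$ of smooth Hermitian line bundles with unitary connections,
where $c_1(E_1)=-e_j$ and $c_1(E_2)=e_{j-1}$. The connections and $I_j$ define
an almost complex structure $J$ on the total space of $E_1\oplus E_2$. With
$\alpha_1,\alpha_2$ the connection forms, put
\[
\Omega=\omega_{t_j}+d\lambda,\qquad
\lambda=\pi|z_1|^2\alpha_1+\pi|z_2|^2\alpha_2 .
\]
This form tames $J$ near the zero section. The circle action with weights
$(1,-1)$ has moment map $\mu=t_j+\pi(|z_1|^2-|z_2|^2)$. Consider
\[
Z_j=\{z_1z_2=\delta s,\ |\mu-t_j|\le\epsilon\}.
\]
The covariant derivative of $z_1z_2-\delta s$ is complex linear, and it is
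surjective along $Z_j$. For small $\delta,\epsilon>0$ the set $Z_j$ lies near
the zero section, so it is a $J$--complex and symplectic submanifold. Its
orbit space is $S\times[t_j-\epsilon,t_j+\epsilon]$. Its fixed set is $C_j$,
with normal bundle $E_1\oplus E_2$ of degree $\Gamma_j^2$.

A level $t>t_j$ is the circle bundle of $E_1$, and a level $t<t_j$ is that of
$E_2^{-1}$. On such a level $\lambda/(t-t_j)$ is a connection form, so the
reduced form has class $w(t)$. It also tames $I_j$. To see this, let $F$ be
the complex line tangent to the fibre of $Z_j\to S$. Lift a nonzero vector
$\xi\in TS$ to a vector $\tilde\xi$ in the symplectic orthogonal of $F$. The
corresponding lift of $I_j\xi$ differs from $J\tilde\xi$ by an element of $F$.
So the reduced form takes the value $\Omega(\tilde\xi,J\tilde\xi)>0$ on
$(\xi,I_j\xi)$.

For small $\epsilon$ the forms $\omega_{t_j\pm\epsilon}$ tame $I_j$ as well.
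By Moser's theorem they are isotopic to the reduced forms at the ends of
$Z_j$. Thus $Z_j$ can be glued to the neighboring regular pieces, and we
obtain $Z$.

\textsl{The ends.} Near $\partial W_-$ use the circle action generated by
$-\pi|z|^2$, and near $\partial W_+$ the one generated by $T+\pi|z|^2$. The
reduced spaces of the boundaries are quartics with the form
$(1-4\eta)\omega_{FS}$. Under the symplectomorphisms of Lemma \ref{forms}(i),
the two circle bundles have Chern classes $-4h_-=-e_{-1}$ and
$4h_+=-e_{21}$. Hence $W_\pm$ can be glued to $Z$.
\end{proof}

\section{Diffeomorphism types of the manifolds $X_w$}

We first express the Wall invariants of $X_w$ in terms of the function
$w(t)^2$ and the genera $g_j$. We then show that these data can be chosen
almost freely, and finally choose them to prove Theorem \ref{mt}.

\subsection{The invariants of $X_w$}

\begin{lemma}\label{hom}
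The manifold $X_w$ is simply--connected and has torsion--free homology. The
class $[\Omega]$ generates $H^2(X_w)\cong\Z$, and
\[
c_1(X_w)=0,\qquad b_3(X_w)=2\sum_j g_j .
\]
\end{lemma}

\begin{proof}
Write $X=X_w$, $X'=W_-\cup Z$ and $Y_\pm=\partial W_\pm$. The group $\pi_1(W)$
is normally generated by a meridian of the quartic, which is an orbit in
$\partial W$. Duality and the exact sequence of $\CP^3$ and the quartic give
$H_1(W)=\Z/4$ and $H_2(W)=0$. The Gysin sequence gives $H_1(Y_+)=\Z/4$,
generated by an orbit, and identifies $H_2(Y_+)$ with
$h_+^\perp\subset\Lambda$.

After changing the product structure of the orbit space by an isotopy, we may
assume that the surfaces $C_j\subset S$ are pairwise transverse. Choose a
point $y_j\in C_j$ which lies on no other $C_i$. Let $D_j\subset Z$ be the
preimage of $\{y_j\}\times[-\eta,t_j]$. This is a disc of area $t_j+\eta$
bounded by an orbit in $Y_-$. The function $\mu$ is Morse--Bott, and its
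critical manifolds are connected, of index two, with oriented negative
bundles. Hence $\pi_1(W_-)\to\pi_1(X')$ is onto, and the discs $D_j$ generate
$H_2(X',W_-)=H_2(Z,Y_-)$. The disc $D_0$ kills the meridian, so $X'$ is
simply--connected. By van Kampen's theorem, so is $X$.

Let $A_j$ be the preimage of $C_j\times[t_j,T+\eta]$. It is a 4--cycle of
$(Z,Y_+)$, smooth outside a finite set. In $Z_j$ it is given by $z_2=0$, while
$D_j$ is the $z_2$--axis over $y_j$. So $A_i\cdot D_j=\delta_{ij}$, and the
$D_j$ form a basis of $H_2(X',W_-)$. The exact sequence of $(X',W_-)$ gives
\[
H_2(X')=\Big\{n=\sum_{j=0}^{21} n_jD_j\ \Big|\ \sum_j n_j\equiv0 \pmod 4\Big\}.
\]
Intersecting with the $A_j$ shows that $a\in h_+^\perp=H_2(Y_+)$ maps to
$\sum_j(a\cdot\Gamma_j)D_j$.

By Definition \ref{def}(d) and the unimodularity of $\Lambda$, there is an
isomorphism $\phi:H_2(X')\to\Lambda$ defined by
\[
\phi(n)\cdot h_-=\frac14\sum_{j=0}^{21}n_j,\qquad
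\phi(n)\cdot\Gamma_j=n_j\quad(0\le j\le20).
\]
Computing $e_{21}$ and $w(T)$ from $h_-$ and the $\Gamma_j$, we get
\[
\sum_{j=0}^{21}\Gamma_j=4h_-+4h_+,\qquad
h_+=(1+4T)h_--\sum_{j=0}^{20}(T-t_j)\Gamma_j .
\]
By the first relation, the composition $H_2(Y_+)\to H_2(X')\to\Lambda$ is the
inclusion of $h_+^\perp$. By the second,
\begin{equation}\label{area}
\phi(n)\cdot h_+=\sum_{j=0}^{21}\Big(t_j+\frac14\Big)n_j .
\end{equation}
Since $H_1(Y_+)\to H_1(W_+)$ is injective and $H_2(W_+)=0$, the
Mayer--Vietoris sequence yields
\[
H_2(X)=H_2(X')/H_2(Y_+)\cong\Lambda/h_+^\perp .
\]
As $h_+$ is primitive, (\ref{area}) defines an isomorphism $H_2(X)\to\Z$.
Poincar\'e duality and the universal coefficient theorem now show that the
homology of $X$ is torsion--free.

The class $D_1-D_0$ is represented by the two discs and an invariant cylinder
in $Y_-$, on which $\Omega$ vanishes. Its area is $t_1\neq0$, and this is also
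its image under (\ref{area}). So $[\Omega]$ generates $H^2(X)$.

The surface $C_j$ has positive area, and
$c_1(X)\cdot C_j=(2-2g_j)+(2g_j-2)=0$. Hence $c_1(X)=0$. Finally
$\chi(W)=4-24=-20$, so
\[
4-b_3(X)=\chi(X)=-40+\sum_{j=0}^{21}(2-2g_j)=4-2\sum_j g_j ,
\]
which gives the value of $b_3$.
\end{proof}

\begin{lemma}\label{inv}
The manifold $X_w$ is diffeomorphic to $M(d,-2c,\sum_j g_j)$, with $[\Omega]$
corresponding to $x$, where
\begin{equation}\label{dc}
d=2+3\int_0^Tw(t)^2\,dt,\qquad
c=44+24T+\sum_{j=0}^{20}(t_{j+1}-t_j)\,e_j^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{hom} and Wall's theorem, it remains to compute $[\Omega]^3$ and
$p_1[\Omega]$. Cut $X_w$ along $Y_\pm$ in the sense of Lerman \cite{L}. We get
two copies of $\CP^3$, with symplectic class $1-4\eta$ times the hyperplane
class, and a closed Hamiltonian circle manifold $\bar Z$. The extrema $S_\pm$
of $\bar Z$ are K3 surfaces with normal Chern classes $-4h_\pm$. The manifold
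$X_w$ is the symplectic sum of these three manifolds. It is cobordant to their
disjoint union by a cobordism over which the symplectic classes extend
\cite[Section 1]{Go}. So both numbers are additive.

By the Duistermaat--Heckman formula \cite{DH}, the contribution of $\bar Z$ to
$[\Omega]^3$ is $3\int_{-\eta}^{T+\eta}w(t)^2dt$. Each of the two end intervals
gives $1-(1-4\eta)^3$, and each copy of $\CP^3$ gives $(1-4\eta)^3$. This
proves the formula for $d$.

We compute $p_1[\Omega]$ on $\bar Z$ by localization \cite{AB}. Let $\tau$ be
the equivariant parameter. On a fixed component the equivariant symplectic
class is $[\Omega]-\mu\tau$, and a normal line bundle of weight $\pm1$ and
Chern class $\nu$ has equivariant Chern class $\pm\tau+\nu$. The contribution
of $C_j$ is
\[
\int_{C_j}\frac{(\tau+\nu_1)^2+(-\tau+\nu_2)^2}{(\tau+\nu_1)(-\tau+\nu_2)}\,
([\Omega]-t_j\tau)=-2\,w(t_j)\cdot\Gamma_j ,
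\]
because on a surface the fraction equals $-2$. Since $p_1(S)=-48$, the
contribution of $S_-$ is
\[
\int_S\frac{p_1(S)+(\tau-4h_-)^2}{\tau-4h_-}\,\big((1-4\eta)h_-+\eta\tau\big)
=-48\eta-16(1-4\eta).
\]
In the same way $S_+$ contributes $-48(T+\eta)-16(1-4\eta)$. Adding
$4(1-4\eta)$ for each copy of $\CP^3$, we obtain
\[
p_1(X_w)[\Omega]=-24-48T-2\sum_{j=0}^{21}w(t_j)\cdot\Gamma_j .
\]
Summation by parts shows that the last sum equals
$32+\sum_{j=0}^{20}(t_{j+1}-t_j)e_j^2$. Hence $p_1(X_w)[\Omega]=-2c$.
\end{proof}

\subsection{Admissible paths with prescribed square}

All our paths begin in the same way. The purpose of the first five corners is
to generate the summand $U^3$ of $\Lambda$.

\begin{example}\label{start}
Write $U^3=\Z^6$, with $y^2=2(y_1y_2+y_3y_4+y_5y_6)$. Take $t_j=j$ for
$j\le5$ and
\[
\begin{array}{ll}
h_-=(1,2,0,0,0,0), & \Gamma_0=(0,1,1,-1,0,0),\\
\Gamma_1=(0,1,1,-1,1,0),\quad & \Gamma_2=(0,1,1,-1,0,1),\\
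\Gamma_3=(0,1,0,0,1,-1), & \Gamma_4=(0,1,1,0,1,-1).
\end{array}
\]
Then $h_-^2=4$ and $\Gamma_j^2=-2$. The differences of the $\Gamma_j$ generate
the span of the last four coordinate vectors, so the six vectors form a basis
of $U^3$. Together with $e_{-1}=4h_-$ they determine $w$ on $(-\infty,5]$, and
one finds
\[
\begin{array}{c|rrrrrr}
j&0&1&2&3&4&5\\ \hline
w(j)^2&4&88&252&452&662&822\\
e_j^2&54&40&24&14&-6&\\
w(j)\cdot\Gamma_j&1&7&14&14&29&
\end{array}
\]
Denote the function $w(t)^2$ on $[0,5]$ by $f_0$. It is positive, since
$2w(j)\cdot w(j+1)=w(j)^2+w(j+1)^2-e_j^2>0$. Moreover
\[
f_0'(5)=154,\qquad 3\int_0^5f_0=5538,\qquad \sum_{j=0}^4e_j^2=126 .
\]
\end{example}

Put
\[
Q(s)=4+30s+54s^2 .
\]
Call a continuous function $f:[0,T]\to(0,\infty)$ a \textsl{profile} if there
are integers $5=t_5<t_6<\dots<t_{21}=T$ with the following properties.
\begin{enumerate}
\item[(1)] $f=f_0$ on $[0,5]$, and $f(t)=Q(T-t)$ on $[t_{20},T]$.
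\item[(2)] For $5\le j\le20$ and $0\le s\le t_{j+1}-t_j$ we have
$f(t_j+s)=f(t_j)+2\sigma_js+k_js^2$, with $\sigma_j\in\Z$ and $k_j\in2\Z$.
\item[(3)] $f'(t_j-0)>f'(t_j+0)$ for $5\le j\le20$.
\end{enumerate}

\begin{lemma}\label{ml}
For every profile $f$ and every $g\ge0$ there is an admissible path $w$ with
$w(t)^2=f(t)$ on $[0,T]$ and $\sum_jg_j=g$.
\end{lemma}

\begin{proof}
We first note that for any two vectors of $U^3$ there is an orthogonal
splitting $U^3=V\oplus U$ such that $V$ contains both. Indeed, $U^2$ is the
lattice of integral $2\times2$ matrices with the form $2\det$. By the theorem
on elementary divisors, an isometry of $U^2$ moves any given vector into the
first copy of $U$. Using this twice, we move the first vector into the first
summand of $U^3$. Using it once more on the last two summands, we move the
second vector into the sum of the first two.

Let $\beta_5,\dots,\beta_{20}$ be a basis of $E_8(-1)^2$. Put $g_5=g$ and
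$g_j=0$ for $j\neq5$. Write $w_j=w(t_j)$, and denote the projection
$\Lambda\to U^3$ by a bar. Starting from Example \ref{start}, we construct
$\Gamma_5,\dots,\Gamma_{20}$ inductively so that $\Gamma_j\in\beta_j+U^3$,
$w^2=f$ on $[0,t_{j+1}]$, and
\begin{equation}\label{prim}
\bar w_{j+1},\ \bar e_j\ \text{ is a basis of a primitive sublattice of }U^3 .
\end{equation}
Since $w_{j+1}-w_j\in\Z e_j$, one may replace $\bar w_{j+1}$ by $\bar w_j$ in
(\ref{prim}). The condition holds for $j=4$. Indeed, in the basis of Example
\ref{start}, the coefficients of $(\Gamma_3,\Gamma_4)$ are $(-1,0)$ in $w_4$
and $(-1,-1)$ in $e_4$.

Let $5\le j\le 20$. We look for $\Gamma_j$ satisfying
\begin{equation}\label{eqs}
\begin{gathered}
w_j\cdot\Gamma_j=w_j\cdot e_{j-1}-\sigma_j,\qquad
e_{j-1}\cdot\Gamma_j=\tfrac12\,(e_{j-1}^2+2g_j-2-k_j),\\
\Gamma_j^2=2g_j-2 .
\end{gathered}
\end{equation}
The right hand sides are integers. Choose a splitting $U^3=V\oplus U$ with
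$\bar w_j,\bar e_{j-1}\in V$, and a basis $u,v$ of the last summand with
$u^2=v^2=0$ and $u\cdot v=1$. Put
\[
\Gamma_j=\beta_j+\gamma+u+Nv,\qquad \gamma\in V,\quad N\in\Z .
\]
The lattice $V$ is unimodular, and $\bar w_j,\bar e_{j-1}$ is part of a basis
of $V$. So $\gamma$ can be chosen to satisfy the first two equations, which do
not involve $N$. The third equation reads $\beta_j^2+\gamma^2+2N=2g_j-2$. It
can be solved for $N$ because $\Lambda$ is even.

For $e_j=e_{j-1}-\Gamma_j$ the equations (\ref{eqs}) give
$w_j\cdot e_j=\sigma_j$ and $e_j^2=k_j$. Hence $w^2=f$ on $[t_j,t_{j+1}]$, and
\[
2w_j\cdot\Gamma_j=f'(t_j-0)-f'(t_j+0)>0 .
\]
The vector $\bar w_j$ is primitive in $V$, and the coefficient of $u$ in
$\bar e_j$ is $-1$. This proves (\ref{prim}) and completes the induction.

The vectors $h_-,\Gamma_0,\dots,\Gamma_{20}$ form a basis of $\Lambda$, and in
particular they are primitive. The vector $h_+=w_{21}$ is primitive by
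(\ref{prim}). Property (1) gives $h_+^2=4$, $h_+\cdot e_{20}=-15$ and
$e_{20}^2=54$. Put $e_{21}=-4h_+$. Then $\Gamma_{21}=e_{20}+4h_+$ satisfies
$\Gamma_{21}^2=-2$ and $h_+\cdot\Gamma_{21}=1$. Thus $w$ is admissible.
\end{proof}

\subsection{Realization of the Wall invariants}

We assemble profiles from simple arcs. Let $q,q',k$ be positive even integers.
The \textsl{step} from $q$ to $q'$ of \textsl{weight} $k$ is the function
\[
q(1-s)^2+(q+q'-k)\,s(1-s)+q's^2,\qquad 0\le s\le1 .
\]
Its leading coefficient is $k$. Its derivatives at $0$ and $1$ are $q'-q-k$
and $q'-q+k$, and three times its integral is $\frac32(q+q')-\frac12k$. If
\begin{equation}\label{good}
|q-q'|<k\le q+q',
\end{equation}
then the step is positive, with negative derivative at $0$ and positive
derivative at $1$.\medskip

\begin{proof}[Proof of Theorem \ref{mt}]
Put $c=-p/2$. By (\ref{wall}) and (\ref{range}), $c$ is an even integer and
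\begin{equation}\label{hyp}
2d+c\equiv0\pmod{12},\qquad c\ge50000,\qquad
\frac c4+12500\le d\le\frac{c^3}{10^6}.
\end{equation}
By Lemmas \ref{constr}, \ref{hom}, \ref{inv} and \ref{ml}, it suffices to find
a profile for which (\ref{dc}) gives these values of $d$ and $c$.

Let $\ell_*=\lfloor c/700\rfloor$. For $1\le\ell\le\ell_*$ define an integer
$m_\ell$ and an even integer $K_\ell$ by
\begin{equation}\label{c}
c=1380+156\ell+24m_\ell+K_\ell,\qquad 432\ell+70\le K_\ell\le432\ell+92 .
\end{equation}
Then $K_\ell$ increases and $m_\ell$ decreases with $\ell$. From
$\ell\le c/700$ and $c\ge50000$ we get
\begin{equation}\label{m}
m_\ell\ge 2\ell+24 .
\end{equation}
Write $Q_\ell=Q(\ell)$ and $q_\ell=\max(2,Q_\ell-216\ell)$. Choose integers
$q,b,r$ with
\[
q\text{ even},\qquad q_\ell\le q\le Q_\ell-2,\qquad 2\le b\le m_\ell-2,\qquad
0\le r\le3 .
\]
Let $f$ consist of $f_0$ followed by these sixteen arcs:
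\begin{enumerate}
\item[1.] the step from $822$ to $4$ of weight $850$;
\item[2.] the arc $Q(s)$, $0\le s\le\ell$;
\item[3.] the step from $Q_\ell$ to $q$ of weight $Q_\ell-q+2$;
\item[4.] the constant $q$ on an interval of length $m_\ell-b-1$;
\item[5.] the step from $q$ to $q+2$ of weight $4$;
\item[6.] the constant $q+2$ on an interval of length $b-1$;
\item[7.] the step from $q+2$ to $Q_\ell$ of weight $Q_\ell-q$;
\item[8--15.] a step from $Q_\ell$ to $Q_\ell+2r$, a step back to $Q_\ell$,
and six steps from $Q_\ell$ to $Q_\ell$, whose weights lie in $[8,2Q_\ell]$
and have sum $K_\ell-2(Q_\ell-q)-6$;
\item[16.] the arc $Q(\ell-s)$, $0\le s\le\ell$.
\end{enumerate}
The weights in 8--15 exist, because the prescribed sum is even and lies
between $64$ and $16Q_\ell$. The first step equals
$822(1-s)^2-24s(1-s)+4s^2$, which is positive. Its derivatives at the ends are
$-1668<f_0'(5)$ and $32>Q'(0)$. All other steps satisfy (\ref{good}), and
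$Q'(\ell)>0$. So the derivative drops at every junction, and $f$ is a profile.

We have $T=2\ell+m_\ell+15$, and the weights of the steps in 3--15 add up to
$K_\ell$. The second expression in (\ref{dc}) therefore equals
\[
44+24(2\ell+m_\ell+15)+126+850+108\ell+K_\ell,
\]
which is $c$ by (\ref{c}). The contributions to $3\int f$ are $5538$ from
$f_0$, $814$ from arc 1, $24\ell+90\ell^2+108\ell^3$ from arcs 2 and 16, and
\[
27Q_\ell+3qm_\ell+6(b+r)-\tfrac12K_\ell
\]
from arcs 3--15. So the first expression in (\ref{dc}) equals
\begin{equation}\label{vol}
B_\ell+3qm_\ell+6(b+r),\qquad
B_\ell=6462+834\ell+1548\ell^2+108\ell^3-\tfrac12K_\ell .
\end{equation}

The sum $b+r$ takes the $m_\ell$ consecutive values $2,\dots,m_\ell+1$. Hence,
as $q,b,r$ vary, (\ref{vol}) takes every value congruent to $B_\ell$ modulo
$6$ in the interval $[d_\ell^-,d_\ell^+]$, where
\[
d_\ell^-=B_\ell+3q_\ell m_\ell+12,\qquad d_\ell^+=B_\ell+3Q_\ell m_\ell .
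\]
By (\ref{c}) we have $2B_\ell+c\equiv0\pmod{12}$. So
$d\equiv B_\ell\pmod 6$ for every $\ell$, and it remains to show that $d$ lies
in one of these intervals.

At the lower end, $q_1=2$, $B_1\le8952$ and $6m_1\le c/4$. So $d_1^-\le d$ by
(\ref{hyp}). At the upper end, $\ell_*\ge c/750$, and (\ref{m}) gives
\[
d_{\ell_*}^+\ge108\ell_*^3+3\cdot54\ell_*^2\cdot2\ell_*=432\,\ell_*^3
\ge\frac{c^3}{10^6}\ge d .
\]
For $1\le\ell<\ell_*$ we have
\begin{gather*}
Q_\ell-q_{\ell+1}=\min(Q_\ell-2,\ 108\ell+132)\ge84\ell,\\
B_{\ell+1}-B_\ell\le2490+3420\ell+324\ell^2 .
\end{gather*}
Together with $m_{\ell+1}\le m_\ell$ and (\ref{m}), these give
\[
d_\ell^+-d_{\ell+1}^-\ge252\ell(2\ell+24)-(2502+3420\ell+324\ell^2)>0 .
\]
Consequently the least $\ell$ with $d\le d_\ell^+$ also satisfies
$d_\ell^-\le d$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mc}]
The pairs $(d,p)$ satisfying (\ref{wall}) form a lattice in $\R^2$. After
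rescaling by $1/R$, the part of the region (\ref{range}) under consideration
converges to $\{0<-p<1,\ -p/8<d<1\}$. This set has area $15/16$, in a
rectangle of area $2$. This proves the first assertion.

Suppose that a compact K\"ahler manifold is homotopy equivalent to
$M(d,p,0)$. It is a 3--fold with $h^{1,0}=h^{2,0}=h^{3,0}=0$. So it is
projective, and $c_1c_2=24\chi(\mathcal O)=24$. In particular its canonical
class $K$ is nonzero. If $K$ were ample, Yau's inequality
$8Kc_2\ge3K^3$ \cite{Y1} would give $c_1c_2<0$. Since $b_2=1$, the 3--fold is
Fano. Then $d\le(-K)^3\le64$ by the classification of Fano 3--folds
\cite{IP}, which contradicts (\ref{range}).
\end{proof}

\end{document}
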